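\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cO}{{\cal O}}
\newcommand{\Hu}{H_{\rm u}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\spe}{{\rm sp}}
\newcommand{\lo}{\longrightarrow}
\newcommand{\Spec}{\operatorname{Spec}}

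\begin{document}
\title{Integral unit root cohomologies of degenerations:\\
finiteness without semistable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

$${\rm ABSTRACT}$$
\noindent
For a proper scheme $X$ over $\Qb$, we study the inductive limit $\Hu^i(X,\Z_p)$ of the $p$-adic \'etale cohomology groups of the special fibers of all proper flat models of $X$. We prove that it is a finitely generated $\Z_p$-module, with no hypothesis on $p$, on the dimension or on the singularities of $X$. If $X$ has a semistable model, then $\Hu^i(X,\Z_p)$ is the cohomology of the special fiber of that model, torsion included. In general $\Hu^i(X,\Z_p)\otimes\Q$ is the potentially unramified part of $H^i(X,\Q_p)$. Thus the slope zero part of Hyodo-Kato cohomology has a canonical finitely generated integral form, whether or not semistable reduction holds. We deduce the finiteness from a local constructibility theorem, which also applies to smooth rigid analytic spaces. The main tool is Smith theory, applied simultaneously to all models of a Galois alteration.

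$${\bf Contents}$$
\noindent\S\ref{sec:intro}. Introduction\par\smallskip
\noindent\S\ref{sec:mod}. Modifications of models\par\smallskip
\noindent\S\ref{sec:desc}. Descent for abstract blow-ups\par\smallskip
\noindent\S\ref{sec:acy}. Local acyclicity of towers of nodal curves\par\smallskip
\noindent\S\ref{sec:smith}. Smith theory and constructibility\par\smallskip
\noindent\S\ref{sec:comp}. Finite generation and comparison theorem\par\smallskip
\noindent References

\section{Introduction}\label{sec:intro}

The starting point of this paper is Nakkajima's theory of weights for the log convergent cohomology of a proper SNCL (=simple normal crossing log) scheme \cite{N}. It leads to two kinds of problems. The first is to prove the monodromy-weight and hard Lefschetz conjectures formulated there. The second is to treat degenerations for which no SNCL special fiber is known, without losing the integral structure. We do not settle either conjecture. We solve the second problem for the part of slope zero, and we leave the parts of positive slope open.

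Let us first recall the semistable case. Let $Y$ be the geometric special fiber of a proper strictly semistable scheme over the ring of integers of a $p$-adic field. Let $Y^{(a)}$ be the disjoint union of the $(a+1)$-fold intersections of its components. The weight spectral sequence (\cite{Mo}, \cite{N}) computes the Hyodo-Kato cohomology \cite{HK} from Tate twists of the crystalline cohomologies of the $Y^{(a)}$'s. Only the untwisted terms contribute to slope zero, and their integral counterpart is the spectral sequence
\begin{equation}\label{eq:ss}
E_1^{a,b}=H^b(Y^{(a)},\Z_p)\Longrightarrow H^{a+b}(Y,\Z_p).
\end{equation}

Next we recall what can be done without a semistable model. With rational coefficients, de Jong's alterations \cite{dJ1} are sufficient (\cite{Be}). They do not directly control $p$-torsion, since their degrees may be divisible by $p$. The analogous problem for open varieties in characteristic $p$ shows that this is a real difficulty. Abe and Crew \cite{AC} have proved that finite generation is incompatible with finite \'etale descent. Ertl, Shiho and Sprang \cite{ESS} have proved that hypercoverings by alterations give groups which depend on the choices in degrees $\geq2$. The finiteness results in \cite{ESS} assume resolution of singularities; see also \cite{Me}. Resolution in positive characteristic has recently been announced (see \cite{JS}). We do not use it. Our problem is in mixed characteristic and concerns all finite extensions of the base at once, so the relevant statement would be the semistable reduction conjecture.

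We now state our results. Let $O$ be the valuation ring of $\Qb$. For a scheme $\cX$ over $O$, let $\cX_\eta$ and $\cX_s$ be its generic and special fibers. A {\it model} of a proper $\Qb$-scheme $X$ is a proper flat $O$-scheme with generic fiber $X$. The models form a cofiltered ordered set.

\begin{defi}
For $\Lambda=\Z/p^n$, $\Z_p$ or $\Q_p$, set
$$\Hu^i(X,\Lambda):=\varinjlim_{\cX}H^i(\cX_s,\Lambda),$$
where $\cX$ runs through the models of $X$. We call it the {\it unit root cohomology} of $X$.
\end{defi}

This is contravariant in $X$. We stress that the limit is not $p$-adically completed. The proper base change theorem gives a specialization map $\spe\colon\Hu^i(X,\Lambda)\lo H^i(X,\Lambda)$. Let $H^i(X,\Q_p)^{\nr}$ be the space of classes fixed by the inertia group of some finite extension of $\Q_p$ over which $X$ is defined. It contains the image of $\spe$.

\begin{theo}[{\bf Finiteness}]\label{theo:fin}
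For every proper scheme $X$ over $\Qb$, the $\Z_p$-modules $\Hu^i(X,\Z_p)$ are finitely generated and the groups $\Hu^i(X,\Z/p^n)$ are finite.
\end{theo}

\begin{theo}[{\bf Comparison theorem}]\label{theo:comp}
Let $X$ be a proper scheme over $\Qb$.

$(1)$ If $\cX$ is a semistable model of $X$, then $H^i(\cX_s,\Lambda)\lo\Hu^i(X,\Lambda)$ is an isomorphism for $\Lambda=\Z/p^n$ and $\Z_p$.

$(2)$ The map $\spe\colon\Hu^i(X,\Q_p)\lo H^i(X,\Q_p)^{\nr}$ is an isomorphism.
\end{theo}

By (1), the abutment of (\ref{eq:ss}) depends only on the generic fiber. Under Fontaine's functor $D_{\rm pst}$, the target in (2) corresponds to the part of slope zero ((\ref{lemm:nr})). Hence $\Hu^i(X,\Z_p)$ is an integral form of the slope zero part of the Hyodo-Kato cohomology of $X$.

Both theorems rest on a local statement. Let $\cX$ be a separated flat $O$-scheme of finite type, and set
$$\Psi^i_{\cX}:=\varinjlim_{\pi}R^i\pi_{s*}\F_p.$$
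Here $\pi\colon\cX'\lo\cX$ runs through the proper morphisms with $O$-flat source which are isomorphisms on the generic fibers.

\begin{theo}[{\bf Constructibility}]\label{theo:con}
The sheaves $\Psi^i_{\cX}$ on $\cX_s$ are constructible.
\end{theo}

\begin{coro}\label{coro:rig}
Let $X$ be a smooth proper rigid analytic space over a finite extension $L$ of $\Q_p$. Then $\varinjlim H^i({\mathfrak X}_s,\F_p)$ is finite, where ${\mathfrak X}_s$ runs through the geometric special fibers of the formal models of $X$ over all finite extensions of $L$ in $\Qb$.
\end{coro}

\begin{coro}\label{coro:pi}
Let $X$ be a connected proper scheme over $\Qb$ with a base point. Then the maximal pro-$p$ quotient of $\varprojlim_{\cX}\pi_1(\cX_s)$ is a finitely presented pro-$p$ group.
\end{coro}

Let us explain the method. By de Jong \cite{dJ2}, an integral $X$ is birational to a quotient $Z/G$, where $Z$ has a model which is a tower of nodal curves. We show that such a model computes $\Hu^i(Z,\F_p)$. The equivariant cohomology of $Z$ does not compute $\Hu^i(Z/G,\F_p)$, because $G$ has fixed points on the special fibers, and these vary with the model. However, Smith's argument bounds the cohomology of a fixed locus without describing that locus. It uses only functorial exact sequences and a bound on the dimension, so it survives the limit over all models.

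The ingredients have the following origins. The exact sequences are those of P.~A.~Smith (see \cite[Chapter III]{Br}). The limit over all models is the Riemann-Zariski space, and our groups are closely related to the tame cohomology of H\"ubner \cite{Hu} and H\"ubner-Schmidt \cite{HS}. The case of degree one belongs to the study of tame fundamental groups of rigid spaces by Achinger, H\"ubner, Lara and Stix \cite{AHLS}. Berkovich \cite{Bk} used Galois alterations to study the topological space underlying $X^{\rm an}$, which accounts for the part of weight zero. Hrushovski and Loeser \cite{HL} proved finiteness theorems for this space without alterations. For semistable $X$, the cohomology of the special fiber was compared rationally with that of $X$ in \cite{Wu}, and we use that result.

The paper is organized as follows. In \S\ref{sec:mod} we collect consequences of the flattening theorem. In \S\ref{sec:desc} we prove descent for abstract blow-ups of the generic fiber. In \S\ref{sec:acy} we calculate $\Psi^i$ for towers of nodal curves. In \S\ref{sec:smith} we prove (\ref{theo:con}) and its corollaries. In \S\ref{sec:comp} we prove (\ref{theo:fin}) and (\ref{theo:comp}); this is the only section which uses $p$-adic Hodge theory.

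\bigskip
\noindent{\bf Notations.}
(1) All sheaves and cohomology groups are \'etale. We use the proper base change theorem and the constructibility of proper direct images (\cite[XII, XIV]{SGA}) without further mention.

(2) A flat scheme of finite type over a valuation ring is of finite presentation (\cite[I, 3.4.7]{RG}). In particular, every model is defined over the ring of integers $O_L$ of a finite extension $L$ of $\Q_p$.

(3) An $O$-scheme is {\it semistable} if it is the base change of an $O_L$-scheme which is \'etale locally isomorphic to $\Spec O_L[x_1,\ldots,x_n]/(x_1\cdots x_r-\varpi)$, where $\varpi$ is a uniformizer.

(4) A {\it nodal curve} is a proper flat morphism of finite presentation whose geometric fibers are connected curves with at most ordinary double points.

\section{Modifications of models}\label{sec:mod}

In this section we fix terminology and prove two standard lemmas.

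Let $\cX$ be a separated flat scheme of finite type over $O$, or more generally over a valuation ring of mixed characteristics $(0,p)$. A {\it modification} of $\cX$ is a proper morphism $\cX'\lo\cX$ which is an isomorphism after inverting $p$ and whose source has no $p$-torsion. An {\it admissible blow-up} is the blow-up of a finitely generated ideal containing a power of $p$. The {\it strict transform} of an $\cX$-scheme is its base change modulo $p$-power torsion.

We use the following results of Raynaud and Gruson (\cite[I, 5.2.2, 5.7.12]{RG}). If $\cZ\lo\cX$ is of finite presentation and is flat after inverting $p$, then its strict transform under a suitable admissible blow-up of $\cX$ is flat. Every modification is dominated by an admissible blow-up. Note also that an admissible blow-up of a quasi-compact open subscheme, or of a closed subscheme, extends to $\cX$: one extends the ideal.

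\begin{lemm}\label{lemm:et}
Let $U\lo\cX$ be separated, \'etale and of finite type, and let $U'\lo U$ be a modification. Then there is an admissible blow-up $\cX'\lo\cX$ such that $U\times_\cX\cX'\lo U$ factors through $U'$. Consequently $\Psi^i_U$ is the restriction of $\Psi^i_\cX$.
\end{lemm}
\begin{proof}
Choose $\cX'$ such that the strict transform $U''$ of $U'$ is flat over $\cX'$. Then $U''$ is flat over the \'etale $\cX'$-scheme $U\times_\cX\cX'$. The morphism $U''\lo U\times_\cX\cX'$ is proper, flat and an isomorphism over a dense open subset. Hence it is finite locally free of degree one.
\end{proof}

\begin{lemm}\label{lemm:tr}
Let $f\colon Z\lo X$ be a finite flat morphism of degree $n>0$ between proper $\Qb$-schemes.

$(1)$ The kernel of $f^*\colon\Hu^i(X,\Z_p)\lo\Hu^i(Z,\Z_p)$ is killed by $n$.

$(2)$ Let $\beta\in H^i(X,\Q_p)$. If $f^*\beta$ is in the image of $\spe$, then so is $\beta$.
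\end{lemm}
\begin{proof}
By flattening, any models of $Z$ and $X$ are dominated by models for which $f$ extends to a finite flat morphism $\cZ\lo\cX$ of degree $n$. Such a morphism has a trace which commutes with base change and satisfies ${\rm Tr}\circ f^*=n$ (\cite[XVII, 6.2.3]{SGA}). This gives (1). If $f^*\beta=\spe(\gamma)$ with $\gamma\in H^i(\cZ_s,\Q_p)$, then $n\beta=\spe({\rm Tr}\,\gamma)$.
\end{proof}

We also need a relative version of $\Psi^i$. Let ${\cal S}$ be a proper flat $O$-scheme and let $X$ be a proper ${\cal S}_\eta$-scheme. Set
$$\cH^i(X/{\cal S}):=\varinjlim_{\cX}R^i(\cX_s\to{\cal S}_s)_*\F_p,$$
where $\cX$ runs through the models of $X$ which map to ${\cal S}$. These are cofinal among all models. We have $\cH^i({\cal S}_\eta/{\cal S})=\Psi^i_{\cal S}$ and $\cH^i(X/\Spec O)=\Hu^i(X,\F_p)$. For a fixed model $g\colon\cX\lo{\cal S}$, the limit of the Leray spectral sequences is
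\begin{equation}\label{eq:leray}
E_2^{a,b}=R^ag_{s*}\Psi^b_\cX\Longrightarrow\cH^{a+b}(X/{\cal S}).
\end{equation}

\section{Descent for abstract blow-ups}\label{sec:desc}

Alterations change the generic fiber birationally. In this section we show that the effect of such a change is controlled in lower dimension. The difficulty is that the closure of an abstract blow-up square need not be an abstract blow-up square.

\begin{prop}\label{prop:desc}
Let $f\colon X'\lo X$ be a morphism of proper $\Qb$-schemes. Let $Y\subset X$ be a closed subscheme such that $f$ is an isomorphism over $X\setminus Y$, and set $Y':=f^{-1}(Y)$. For $\Lambda=\Z/p^n,\Z_p,\Q_p$ there is an exact sequence
$$\cdots\to\Hu^i(X,\Lambda)\to\Hu^i(X',\Lambda)\oplus\Hu^i(Y,\Lambda)\to\Hu^i(Y',\Lambda)\to\Hu^{i+1}(X,\Lambda)\to\cdots,$$
which $\spe$ maps to the corresponding sequence for \'etale cohomology. There is an analogous exact sequence of the sheaves $\cH^i(-/{\cal S})$.
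\end{prop}
\begin{proof}
By a {\it pair} we mean a morphism $\cX'\lo\cX$ of models extending $f$. Let $\cY\subset\cX$ and $\cY'\subset\cX'$ be the schematic closures of $Y$ and $Y'$. By \S\ref{sec:mod}, these closures are cofinal among the models of $Y$ and $Y'$. By a {\it triple} we mean a pair with a closed subset $W\subset\cX_s$ containing $\cY_s$, such that $\cX'\lo\cX$ is an isomorphism outside $W\cup\cY$. Let $W'\subset\cX'_s$ be the inverse image of $W$. A morphism of triples is a morphism of pairs which respects the subsets $W$.

We claim that every pair $(\cX,\cX')$ is dominated by a triple $(\cX_2,\cX'_2,W_2)$ such that $W_2$ maps into $\cY_s$ and $W'_2$ maps into $\cY'_s$.

Let $I$ and $I'$ be the ideals of $\cY$ and $\cY'$. They are finitely generated, and $I'$ agrees with $I\cO_{\cX'}$ after inverting $p$. Hence $p^cI'\subset I\cO_{\cX'}$ for some $c$. Let $\cX_1$ be the blow-up of $(I,p^{c+1})$, and let $\cX'_1$ be the strict transform of $\cX'$. The closure $\cY_1$ lies in the open subset where $I\cO_{\cX_1}\subset(p^{c+1})$. Above this open subset we have $I'\cO_{\cX'_1}\subset(p)$. Therefore every point of $\cX'_1$ above $\cY_{1,s}$ maps into $\cY'_s$.

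The morphism $\cX'_1\lo\cX_1$ is a modification over $\cX_1\setminus\cY_1$. Choose an admissible blow-up of $\cX_1\setminus\cY_1$ which dominates it, and extend this to an admissible blow-up $\cX_2$ of $\cX_1$. Let $\cX'_2$ be the strict transform of $\cX'_1$, and let $W_2$ be the inverse image of $\cY_{1,s}$. This triple proves the claim.

By the claim, the triples form a cofiltered ordered set, which is cofinal among the pairs. For each triple, $\cX'_s\lo\cX_s$ is proper and is an isomorphism outside $W$. Hence we have an exact sequence
$$\cdots\to H^i(\cX_s,\Lambda)\to H^i(\cX'_s,\Lambda)\oplus H^i(W,\Lambda)\to H^i(W',\Lambda)\to\cdots.$$
Again by the claim, the inclusions $\cY_s\subset W$ and $\cY'_s\subset W'$ are isomorphisms of pro-objects, when all these are given their reduced structures. Passing to the limit, we obtain the desired sequence. The same argument applies to the direct images on ${\cal S}_s$.
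\end{proof}

Taking $Y=X_{\rm red}$ and $X'=\emptyset$, we see in particular that our invariants depend only on $X_{\rm red}$.

\section{Local acyclicity of towers of nodal curves}\label{sec:acy}

We say that $\cX$ is {\it acyclic} if $\Psi^0_\cX=\F_p$ and $\Psi^i_\cX=0$ for $i>0$. By (\ref{lemm:et}) this is an \'etale local property. In this section we prove that towers of nodal curves over $O$ are acyclic. We begin with a single curve over a valuation ring of arbitrary rank.

\begin{lemm}\label{lemm:val}
Let $V$ be a strictly henselian valuation ring of mixed characteristics $(0,p)$ with fraction field $F=V[1/p]$. Let $\cC$ be a nodal curve over $V$, and let $z$ be a geometric point of its closed fiber. Then
$$\varinjlim_{\cD}H^j(\cD_z,\F_p)=\begin{cases}\F_p&(j=0),\\0&(j>0),\end{cases}$$
where $\cD$ runs through the modifications of $\cC$ and $\cD_z$ is the fiber over $z$.
\end{lemm}
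\begin{proof}
Fix $\cD$. The integral closure $\overline V$ of $V$ in an algebraic closure $\overline F$ is a valuation ring. Its residue field is purely inseparable over that of $V$.

There is a nodal curve $\overline\cE$ over $\overline V$ with a modification $\overline\cE\lo\cD_{\overline V}$, equivariant under ${\rm Gal}(\overline F/F)$. If $\cC_F$ is smooth, take the stable modification of $\cD_{\overline V}$. It exists and is unique by Temkin's theorem (\cite[\S1]{Te}), and so it is equivariant. In general, choose a proper flat $V$-model of the normalization of $\cC_F$ which maps to $\cD$, and mark the closure of the inverse image of the nodes. In the stable modification of this marked curve over $\overline V$, the marking consists of disjoint sections in the smooth locus. Glue in pairs the sections lying over the same node.

The curve and the action descend to a projective nodal curve $\cE$ over the integral closure of $V$ in a finite Galois extension of $F$. Let $\Gamma$ be the Galois group, and set $Q:=\cE/\Gamma$. The morphism $Q\lo\cD$ is an isomorphism on the generic fibers.

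The scheme $Q$ need not be of finite type, but it is a limit of modifications. Indeed, let $s_1,\ldots,s_m$ generate an ample invertible sheaf on $\cE$. The coefficients of the polynomial $\prod_{\gamma\in\Gamma}(\sum_it_i\gamma(s_i))$ are invariant sections of an ample sheaf, and they have no common zero. They define an affine and universally closed, hence integral, morphism $Q\lo\cD\times_V\PP^N_V$. Write the direct image of $\cO_Q$ as the union of its finite subalgebras. This expresses $Q$ as a limit of modifications of $\cD$ with affine transition morphisms. Since \'etale cohomology commutes with such limits, it suffices to prove that $Q_z$ has the $\F_p$-cohomology of a point.

Let $E$ be the reduced fiber of $\cE\lo\cC$ over $z$. It is also the reduced fiber of the modification $\overline\cE\lo\cC_{\overline V}$ between nodal curves. The fibers of such a modification are points or trees of projective lines: they are connected, and the two closed fibers have the same arithmetic genus. The group $\Gamma$ acts on $E$ over the algebraically closed field of $z$, and $E/\Gamma\lo Q_z$ is a universal homeomorphism.

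The scheme $E/\Gamma$ is connected, proper and of dimension $\leq1$ in characteristic $p$. Hence $H^0(E/\Gamma,\F_p)=\F_p$, and $H^j(E/\Gamma,\F_p)=0$ for $j\geq2$ by the Artin-Schreier sequence. An $\F_p$-torsor on $E/\Gamma$ becomes trivial on the simply connected scheme $E$. It is therefore given by a character of $\Gamma$ which is trivial on the stabilizer of every closed point of $E$. Every element of $\Gamma$ has a fixed point on $E$, since it fixes a vertex or an edge of the dual tree, and every automorphism of $\PP^1$ has a fixed point. Thus $H^1(E/\Gamma,\F_p)=0$.
\end{proof}

\begin{prop}\label{prop:tower}
Let $\cC\lo\cX$ be a nodal curve. If $\cX$ is acyclic, then so is $\cC$.
\end{prop}
\begin{proof}
Let $z$ be a geometric point of $\cC_s$, with image $x$ in $\cX_s$. Consider the pairs $(\cX',\cC')$, where $\cX'$ is a modification of $\cX$ and $\cC'$ is an admissible blow-up of $\cC\times_\cX\cX'$. They form a cofiltered ordered set, and the $\cC'$ are cofinal among the modifications of $\cC$. Each pair gives a proper surjection of fibers $g'\colon\cC'_z\lo\cX'_x$. Set
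$$K'^0:={\rm Coker}(\F_p\to g'_*\F_p),\qquad K'^j:=R^jg'_*\F_p\quad(j>0).$$
It suffices to prove the following:
\begin{quote}
$(*)$ For every pair and every $j$, there is a dominating pair $(\cX'',\cC'')$ such that the map from the pull-back of $K'^j$ to $K''^j$ is zero.
\end{quote}
Indeed, the limit of the Leray spectral sequences then gives $(\Psi^i_\cC)_z=(\Psi^i_\cX)_x$.

Suppose that $(*)$ is false. For each dominating pair, the locus where the map is nonzero is a nonempty constructible subset of $\cX''_x$. These subsets form a projective system of compact Hausdorff spaces for the constructible topology, so their limit is nonempty. We obtain a compatible system of geometric points $x''$ of the $\cX''$ at which the map is never zero.

Let $R$ be the inductive limit of the strict henselizations of the $\cX''$ at the $x''$. This is a strictly henselian local ring without $p$-torsion. By (\ref{lemm:et}), every finitely generated ideal of $R$ which contains a power of $p$ is principal. Set ${\mathfrak p}:=\bigcap_np^nR$. If $a\notin p^nR$, then the principal ideal $(a,p^n)$ must be generated by $a$. Thus every element outside ${\mathfrak p}$ divides a power of $p$, and of two such elements one divides the other. Moreover ${\mathfrak p}=p{\mathfrak p}$. It follows that $V:=R/{\mathfrak p}$ satisfies the assumptions of (\ref{lemm:val}).

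By (\ref{lemm:val}), the finite group $(K'^j)_{x'}$ dies on the fiber over $z$ of an admissible blow-up of $\cC_V$. Since $R/p^n=V/p^n$, its center comes from a finitely generated ideal $J$ on $\cC_R$ containing a power of $p$. After multiplying $J$ by the center of $\cC'$, we may assume that the blow-up $B$ of $J$ maps to $\cC'$. The ideal ${\mathfrak p}\cO_B$ is $p$-divisible, so $B\otimes_RV$ has no $p$-torsion. Hence $B\otimes_RV$ is the blow-up of $\cC_V$, and our group dies on $B_z$.

The ideal $J$ is defined on $\cC\times_\cX U$ for an affine \'etale neighborhood $U$ of some $x''$. The scheme $B$ is the limit of the corresponding blow-ups $B_U$, with affine transition morphisms. Hence our group dies on the fiber of some $B_U$. Apply (\ref{lemm:et}) to the \'etale morphism $\cC\times_\cX U\lo\cC\times_\cX\cX''$. We obtain a dominating pair whose fiber over $(z,x'')$ maps to that of $B_U$. This contradicts the choice of the $x''$.
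\end{proof}

\begin{coro}\label{coro:acy}
Let $\cX$ be a composite of nodal curves over $\Spec O$, or a semistable $O$-scheme. Then $\cX$ is acyclic. If $\cX$ is proper, then $H^i(\cX_s,\Z/p^n)=\Hu^i(\cX_\eta,\Z/p^n)$.
\end{coro}
\begin{proof}
The scheme $\Spec O$ has no nontrivial modification, so the first case follows from (\ref{prop:tower}). For a function $b$ on a scheme, the curve $uv=b$ over that scheme is open in the nodal curve $uv=bw^2$ in $\PP^2$. The affine line is open in $\PP^1$. The standard semistable scheme is obtained from $\Spec O$ by iterating these two constructions. Thus the second case follows from (\ref{prop:tower}) and (\ref{lemm:et}). The last assertion follows from (\ref{eq:leray}) and induction on $n$.
\end{proof}

\section{Smith theory and constructibility}\label{sec:smith}

In this section we prove (\ref{theo:con}). Fix a proper flat $O$-scheme ${\cal S}$. We call a proper ${\cal S}_\eta$-scheme $X$ {\it good} if all the sheaves $\cH^i(X/{\cal S})$ are constructible. Recall that constructible $\F_p$-sheaves on a noetherian scheme are stable under subobjects, quotients and extensions (\cite[IX, \S2]{SGA}).

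The following proposition is the key step.

\begin{prop}\label{prop:smith}
Let $\cZ$ be a projective flat $O$-scheme over ${\cal S}$, with generic fiber $Z$. Let a finite group $G$ act on $\cZ$ over ${\cal S}$. If $Z$ is good, then so is $Z/G$.
\end{prop}
\begin{proof}
Let $\cZ'$ run through the admissible blow-ups of $\cZ$ in $G$-stable ideals. They are cofinal among the models of $Z$, since an ideal may be replaced by the product of its translates. For a subgroup $H$, the quotients $\cZ'/H$ are cofinal among the models of $Z/H$, since an admissible ideal of $\cZ/H$ may be pulled back to $\cZ$. The morphism $\cZ'_s/H\lo(\cZ'/H)_s$ is a universal homeomorphism. Thus the schemes $\cZ'_s/H$ compute $\cH^i((Z/H)/{\cal S})$.

Let $q\colon\cZ'_s\lo\cZ'_s/G$ be the projection, and set $A:=q_*\F_p$. For a family $M$ of sheaves on the $\cZ'_s/G$ with compatible pull-back maps, set
$$T^m(M):=\varinjlim_{\cZ'}R^m(\cZ'_s/G\to{\cal S}_s)_*M.$$
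By assumption the $T^m(A)$ are constructible, and we have to show that the $T^m(\F_p)$ are. All the special fibers have dimension $\leq\dim Z$. Hence $T^m(M)=0$ for $m>2\dim Z$ and every family $M$ of $\F_p$-sheaves.

First assume that $G$ has order $p$, with generator $\sigma$. Let $\iota$ be the closed immersion of the image of the fixed locus in $\cZ'_s/G$, and set $B:=\iota_*\F_p$. For $1\leq r\leq p-1$, set $A_r:=(\sigma-1)^rA$. We have exact sequences
\begin{gather}
0\lo A_{p-r}\lo A\xrightarrow{((\sigma-1)^r,\ {\rm res})}A_r\oplus B\lo0,\label{eq:s1}\\
0\lo A_{p-1}\lo\F_p\lo B\lo0.\label{eq:s2}
\end{gather}
Indeed, at a free orbit the stalk of $A$ is $\F_p[G]$ and that of $B$ is zero. At a fixed point the stalks of $A$ and $B$ are $\F_p$ and those of the $A_r$ are zero. An equivariant morphism sends fixed points to fixed points, so both sequences are functorial in $\cZ'$.

From (\ref{eq:s1}) we obtain an exact sequence
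$$T^m(A)\lo T^m(A_r)\oplus T^m(B)\lo T^{m+1}(A_{p-r}).$$
By descending induction on $m$, simultaneously for all $r$, the sheaves $T^m(A_r)$ and $T^m(B)$ are constructible. By (\ref{eq:s2}), so is $T^m(\F_p)$.

If $G$ is a $p$-group, divide by a central subgroup of order $p$ and use induction on the order of $G$. In general, let $P$ be a Sylow $p$-subgroup. Then $T^m(A^P)=\cH^m((Z/P)/{\cal S})$ is constructible. The operator $[G:P]^{-1}\sum_{g\in G/P}g$ is a retraction of $A^P$ onto $A^G=\F_p$, functorial in $\cZ'$. Hence $T^m(\F_p)$ is a direct factor of $T^m(A^P)$.
\end{proof}

\begin{theo}\label{theo:good}
Every proper ${\cal S}_\eta$-scheme $X$ is good. In particular, $\Hu^i(X,\Z/p^n)$ is finite for every proper $\Qb$-scheme $X$.
\end{theo}
\begin{proof}
We use induction on $d=\dim X$. By (\ref{prop:desc}) and the induction hypothesis, we may assume that $X$ is integral. For the same reason, goodness is invariant under proper birational morphisms in dimension $d$. The case $d=0$ is clear.

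Choose a model of $X$ over ${\cal S}$, and descend it to a scheme $\cX_0$ over some $O_L$. We apply de Jong's theorem \cite[Theorem 5.9]{dJ2}. It gives a finite extension $L'/L$ and an alteration $\cZ_0\lo\cX_0$ with the following properties. The scheme $\cZ_0$ is a composite of projective, generically smooth nodal curves over $O_{L'}$. A finite group $G'$ acts compatibly on $\cZ_0$ over $\cX_0$ and on $L'$. The fixed field of $G'$ in the function field of $\cZ_0$ is purely inseparable over, hence equal to, the function field of $\cX_0$.

Let $G$ be the kernel of the action of $G'$ on $L'$. Set $\cZ:=\cZ_0\otimes_{O_{L'}}O$ and $Z:=\cZ_\eta$. By Galois theory, $Z/G\lo X$ is birational. By (\ref{coro:acy}) and (\ref{eq:leray}), $\cH^i(Z/{\cal S})$ is the $i$-th direct image of $\F_p$ under the proper morphism $\cZ_s\lo{\cal S}_s$. Thus $Z$ is good. By (\ref{prop:smith}) $Z/G$ is good, and hence so is $X$.

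For the last assertion, take ${\cal S}=\Spec O$ and use induction on $n$.
\end{proof}

\begin{proof}[Proof of {\rm(\ref{theo:con})}]
By (\ref{lemm:et}) we may assume that $\cX$ is affine, and then replace it by a flat projective closure. Apply (\ref{theo:good}) with ${\cal S}=\cX$ and $X=\cX_\eta$.
\end{proof}

\begin{proof}[Proof of {\rm(\ref{coro:rig})}]
Fix a formal model ${\mathfrak X}$ over $O_L$; its special fiber is proper. Define $\Psi^i_{\mathfrak X}$ by using the admissible formal blow-ups over all finite extensions of $L$. These are cofinal among the formal models, and they extend from open subsets, so the definition is Zariski local. Since $X$ is smooth, ${\mathfrak X}$ is locally the completion of a flat $O_L$-scheme of finite type (\cite[Th\'eor\`eme 7]{El}). This scheme has the same admissible ideals as its completion, and the blow-ups have the same special fibers. Hence $\Psi^i_{\mathfrak X}$ is constructible by (\ref{theo:con}). The spectral sequence with $E_2$-terms $H^a({\mathfrak X}_s,\Psi^b_{\mathfrak X})$ gives the finiteness.
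\end{proof}

\begin{proof}[Proof of {\rm(\ref{coro:pi})}]
Let $\Pi$ be the limit of the fundamental groups, and let $\Pi^{(p)}$ be its maximal pro-$p$ quotient. The Hochschild-Serre spectral sequences give $H^1(\Pi^{(p)},\F_p)=\Hu^1(X,\F_p)$ and injections
$$H^2(\Pi^{(p)},\F_p)\lo H^2(\Pi,\F_p)\lo\Hu^2(X,\F_p).$$
A pro-$p$ group with finite $H^1$ and $H^2$ is finitely presented.
\end{proof}

\section{Finite generation and comparison theorem}\label{sec:comp}

In this section we pass from $\F_p$ to $\Z_p$. An argument is needed, because finiteness modulo $p$ does not prevent an inductive limit from containing $\Q_p$ or $\Q_p/\Z_p$.

We call a $p$-adic representation $M$ of the Galois group of a finite extension of $\Q_p$ {\it effective} if it is potentially semistable and ${\rm Fil}^0D_{\rm dR}(M)=D_{\rm dR}(M)$. This property passes to subquotients. For every proper $X$, the representation $H^i(X,\Q_p)$ is effective (\cite{Be}). We denote by $M^{\nr}$ the largest potentially unramified subrepresentation.

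\begin{lemm}\label{lemm:nr}
If $M$ is effective, then $D_{\rm pst}(M^{\nr})$ is the slope zero part of $D_{\rm pst}(M)$. Consequently $M\mapsto M^{\nr}$ is exact on effective representations, and $M(-j)^{\nr}=0$ for $j>0$.
\end{lemm}
\begin{proof}
We may assume that $M$ is semistable. Let $D\subset D_{\rm st}(M)$ be the part of slopes $\leq0$. It is stable under $N$, because $N$ lowers slopes. Weak admissibility gives $0\leq t_H(D)\leq t_N(D)\leq0$. Hence $D$ has pure slope zero, $N$ vanishes on it, and its filtration is concentrated in degree zero. It is weakly admissible, and so it corresponds to an unramified subrepresentation (\cite{Fo}). Conversely, a potentially unramified representation has pure slope zero.
\end{proof}

We use the following known result.

\begin{theo}[{\cite{Ts}, \cite{Wu}}]\label{theo:known}
Let $\cZ$ be the base change to $O$ of a projective strictly semistable $O_L$-scheme. Then $\spe\colon H^i(\cZ_s,\Q_p)\lo H^i(\cZ_\eta,\Q_p)^{\nr}$ is an isomorphism.
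\end{theo}

By Tsuji's semistable comparison theorem and (\ref{lemm:nr}), this is the slope zero case of the $p$-adic local invariant cycle theorem for semistable schemes.

\begin{proof}[Proof of {\rm(\ref{theo:fin})} and {\rm(\ref{theo:comp})}]
The statements with coefficients $\Z/p^n$ are (\ref{coro:acy}) and (\ref{theo:good}). Consider the following property of a proper $\Qb$-scheme $X$:
\begin{quote}
$P(X)$: for all $i$, the module $\Hu^i(X,\Z_p)$ is finitely generated and $\spe\colon\Hu^i(X,\Q_p)\lo H^i(X,\Q_p)^{\nr}$ is bijective.
\end{quote}
We prove $P(X)$ by induction on $d=\dim X$. The case $d=0$ is clear.

Suppose that $P(Y)$ and $P(Y')$ hold in the situation of (\ref{prop:desc}). Then $P(X)$ and $P(X')$ are equivalent, by (\ref{lemm:nr}) and the five lemma. Thus we may assume that $X$ is integral, and $P$ is invariant under proper birational morphisms in dimension $d$.

\smallskip
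{\it Step 1. Let $Z$ be smooth, connected and projective of dimension $d$, and let $Z_1\lo Z$ be proper and birational. Then $\Hu^i(Z,\Q_p)\lo\Hu^i(Z_1,\Q_p)$ is injective.}

By Hironaka \cite{Hi}, $Z_1$ is dominated by a sequence of blow-ups of $Z$ with smooth centers. It suffices to treat one blow-up, with center $Y$ and exceptional divisor $E$. The projective bundle formula and (\ref{lemm:nr}) give $H^i(Y,\Q_p)^{\nr}=H^i(E,\Q_p)^{\nr}$. By $P(Y)$ and $P(E)$, we have $\Hu^i(Y,\Q_p)=\Hu^i(E,\Q_p)$ for all $i$. By (\ref{prop:desc}), the blow-up induces an isomorphism on $\Hu^i(-,\Q_p)$.

\smallskip
{\it Step 2. Let $\cZ$ be as in {\rm(\ref{theo:known})}, with connected generic fiber $Z$ of dimension $d$. Then $P(Z)$ holds.}

Let $\alpha\in H^i(\cZ'_s,\Q_p)$ be a class on a model $\cZ'$ of $Z$ such that $\spe(\alpha)=0$. By \cite[Theorem 6.5]{dJ1}, there is an alteration $\cW\lo\cZ'$ with $\cW$ as in (\ref{theo:known}). By (\ref{theo:known}), $\alpha$ vanishes on $\cW_s$. Flatten $\cW_\eta\lo Z$ by a blow-up $Z_1\lo Z$. The strict transform $W_1$ is finite and flat over $Z_1$, and it maps to $\cW_\eta$. Thus $\alpha$ vanishes in $\Hu^i(W_1,\Q_p)$. By (\ref{lemm:tr}) (1) it vanishes in $\Hu^i(Z_1,\Q_p)$, and by Step 1 it vanishes in $\Hu^i(Z,\Q_p)$.

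Hence the second map in
$$H^i(\cZ_s,\Q_p)\lo\Hu^i(Z,\Q_p)\lo H^i(Z,\Q_p)^{\nr}$$
is injective. The composite is bijective by (\ref{theo:known}), so both maps are bijective. Now consider the cone of
\begin{equation}\label{eq:cone}
R\Gamma(\cZ_s,\Z_p)\lo\varinjlim_{\cZ'}R\Gamma(\cZ'_s,\Z_p).
\end{equation}
Multiplication by $p$ is bijective on its cohomology by (\ref{coro:acy}). We have just shown that this cohomology is $p$-power torsion. Hence the cone is zero, and $P(Z)$ follows.

\smallskip
{\it Step 3. The general case.}

By \cite[Theorem 6.5]{dJ1}, there is an alteration $Z\lo X$ with $Z$ as in Step 2. Flattening gives proper birational morphisms $X_1\lo X$ and $Z_1\lo Z$, and a finite flat morphism $Z_1\lo X_1$ of some degree $n>0$. By Step 2 and birational invariance, $P(Z_1)$ holds. It suffices to prove $P(X_1)$.

By (\ref{lemm:tr}), $\spe$ is bijective for $X_1$. Let $T$ be the kernel of $\Hu^i(X_1,\Z_p)\lo\Hu^i(Z_1,\Z_p)$. It is killed by $n$. The subgroup of $\Hu^i(X_1,\Z_p)$ killed by $p$ is a quotient of $\Hu^{i-1}(X_1,\F_p)$, which is finite by (\ref{theo:good}). Therefore $T$ is finite. Since $\Hu^i(Z_1,\Z_p)$ is finitely generated, so is $\Hu^i(X_1,\Z_p)$. This completes the induction.

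\smallskip
It remains to prove (\ref{theo:comp}) (1) for $\Z_p$ and an arbitrary semistable model. For such a model, the cone of (\ref{eq:cone}) now has finitely generated cohomology, on which $p$ is bijective by (\ref{coro:acy}). Hence the cone is zero.
\end{proof}

\begin{rema}
(1) By (\ref{theo:fin}), there is a morphism of models $\cX''\lo\cX'$ such that, for every $i$, $\Hu^i(X,\Z_p)$ is isomorphic to the image of $H^i(\cX'_s,\Z_p)\lo H^i(\cX''_s,\Z_p)$. Indeed, choose $\cX'$ carrying generators, and then choose $\cX''$ on which the finitely generated kernels die.

(2) The restriction to slope zero enters through (\ref{eq:s1}) and (\ref{eq:s2}). At a fixed point, the constant sheaf has the same stalk upstairs and downstairs, and the group acts trivially on it. This fails for the de Rham-Witt sheaves. Our argument therefore does not give finite generation in positive slopes.
\end{rema}

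\end{document}
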